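# The sharp total variation threshold for the late points of random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the set of points not yet visited by a random walk is close in total variation to an i.i.d. set. On $\mathbb Z_n^d$, $d\ge3$, the transition occurs at the fraction $(1+p_d)/2$ of the cover time, and we find its limit profile. This settles a question of Miller and Sousi. We also find the threshold on every vertex-transitive graph of bounded degree. Finally, on the torus, the unvisited set is a union of independent clusters above a second threshold $\max\{1/2,2/d\}$, and no local model describes it below that threshold.

## 1. Introduction

Let $G$ be a finite connected vertex-transitive graph with $V$ vertices, diameter $D$ and degree at most $\Delta$. Limits are taken as $V\to\infty$ with $\Delta$ fixed. Let $X$ be the rate-one simple random walk with uniform starting point, and let $T_K$ be the hitting time of $K$. Put
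$$U(t)=\{x:T_x>t\},\qquad Z=\mathbb E T_x,\qquad t_\alpha=\alpha Z\log V .$$
On $\mathbb Z_n^d$, $d\geq 3$, the time $t_1$ is asymptotic to the expected cover time. Let $\mathrm{Ber}(p)$ be the set containing each vertex independently with probability $p$. Let $p_d$ be the return probability of the walk on $\mathbb Z^d$, and set $\alpha_*=(1+p_d)/2$.

### Previous results

Miller and Sousi [MS] proved on $\mathbb Z_n^d$, with an asymptotically equivalent time scale, that the total variation distance between the $\alpha$-late points and $\mathrm{Ber}(V^{-\alpha})$ tends to $1$ for $\alpha<\alpha_*$ and to $0$ for $\alpha$ close to $1$. They asked three questions.

1. Is there a sharp transition, and is it at $\alpha_*$?
2. Below the transition, is the set described by independent points with local decorations?
3. For which other graphs do their theorems hold?

The best previous answers are as follows.

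* Olesker-Taylor and Sousi [OS] proved convergence in total variation for $\alpha>\frac34(d-\frac23)/(d-1)$.
* Prévost, Rodriguez and Sousi [PRS] proved a transition at $\alpha_*$ for a weaker comparison with *sprinkling*: the late points are sandwiched between i.i.d. sets of slightly different densities. In this sense they also treated $\alpha=\alpha_*$, and described the set by independent patterns for $\alpha>1/2$.
* Berestycki, Hermon and Teyssier [BHT] treated transitive graphs at times when $O(1)$ points remain. There uniformity holds if and only if $D^2\log V=o(V)$. They record the total variation transition on the torus as open.

### New results

Let $\mathsf R_{\min}$ be the least effective resistance between distinct vertices, and let $\mathsf R_{\rm av}$ be the average resistance over all $V^2$ pairs. Define
$$\alpha_{\rm loc}=1-\frac{\mathsf R_{\min}}{2\mathsf R_{\rm av}},\qquad \alpha_c(G)=\max\Big\{\alpha_{\rm loc},\ \frac{2\log D}{\log V}\Big\}.$$
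Let $\tau_k$ be the first time at which exactly $k$ vertices are unvisited.

**Theorem 1.** *Fix $\varepsilon>0$, and let $\alpha\in[\varepsilon,1-\varepsilon]$, possibly depending on $G$.*

*(a) If $\alpha\ge\alpha_c+\varepsilon$, then $d_{\rm TV}(U(t_\alpha),\mathrm{Ber}(V^{-\alpha}))\le V^{-c}$ for large $V$, where $c=c(\varepsilon)>0$. Moreover, for $k=\lceil V^{1-\alpha}\rceil$, the total variation distance between $U(\tau_k)$ and a uniform $k$-subset tends to $0$.*

*(b) If $\alpha\le\alpha_c-\varepsilon$, then $d_{\rm TV}(U(t_\alpha),\mathrm{Ber}(V^{-\alpha}))\to1$.*

Together with Lemma 4(ii), this shows that uniformity holds for some fixed $\alpha\in(0,1)$ if and only if $\limsup \log D/\log V<1/2$. This answers Question 3 for transitive graphs of bounded degree. The next two theorems answer Questions 1 and 2.

**Theorem 2.** *Let $G=\mathbb Z_n^d$, $d\ge3$. Then*
$$d_{\rm TV}\big(U(t_\alpha),\mathrm{Ber}(V^{-\alpha})\big)\longrightarrow
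\begin{cases}0,&\alpha_*<\alpha<1,\\ 1-\exp(-de^{-s}),&\alpha=\alpha_*(1+s/\log V),\ s\in\mathbb R,\\ 1,&0<\alpha<\alpha_*.\end{cases}$$
*The same holds for the discrete-time walk. The threshold for uniformity of $U(\tau_k)$, $k=\lceil V^{1-\alpha}\rceil$, is also $\alpha_*$.*

Write $g$ and $\operatorname{cap}$ for the Green function and capacity on $\mathbb Z^d$.

**Theorem 3.** *Let $G=\mathbb Z_n^d$, $d\ge3$, and put $\alpha_\dagger=\max\{1/2,2/d\}$.*

*(a) Let $\alpha_\dagger<\alpha<1$, and fix $r=r(\alpha,d)$ large enough. Let $\mathcal P$ consist of the nonempty sets $K$ of diameter at most $r$ with $g(0)\operatorname{cap}K<2$. Select each $K\in\mathcal P$ independently with probability*
$$w_K=\sum_{K\subseteq K'\in\mathcal P}(-1)^{|K'\setminus K|}\,\mathbb P(K'\subseteq U(t_\alpha))=(1+o(1))V^{-\alpha g(0)\operatorname{cap}K},$$
*and let $\Pi$ be the union of the selected sets. Then $d_{\rm TV}(U(t_\alpha),\Pi)\to0$.*

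*(b) Let $0<\alpha<\alpha_\dagger$. Let $\Omega$ be any translation-invariant random set of density $V^{-\alpha+o(1)}$ with range of dependence $n^{o(1)}$. Then $d_{\rm TV}(U(t_\alpha),\Omega)\to1$.*

Thus for $d=3$ and $1/2<\alpha<2/3$, the sprinkling in [PRS] cannot be removed. Note also that Theorem 2 holds for $d=3$ only because $p_3=0.3405\ldots$ exceeds $1/3$.

### Method

As in the Chen–Stein method used in [OS, PRS], we compare $U$ with $U$ conditioned to contain a given point. We make this comparison in squared Hellinger distance, so that long-range correlations enter through their squares. The cost of conditioning at one point is bounded by a small error plus a small multiple of the same cost at other points. Iterating this inequality, in the spirit of the Kirkwood–Salsburg equations, gives a general Poisson approximation theorem (Theorem 6). The diameter obstruction comes from a separate anti-concentration argument.

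## 2. Preliminaries

Put $\lambda=\log V$. We write $a\lesssim b$ for $a\le C\lambda^Cb$, so **this symbol hides powers of $\log V$**. Constants depend only on fixed parameters, and $V$ is always large. "Whp" means with probability tending to one.

Let $P_s$ be the heat kernel and $t_{\rm rel}$ the relaxation time. We use these standard facts [AF, LP]:
$$t_{\rm rel}\le2\Delta D^2,\qquad |VP_s(x,y)-1|\le Ve^{-s/t_{\rm rel}},\tag{1}$$
$$\rho(x,y):=1-\frac{\mathbb E_xT_y}{Z}=\frac1Z\int_0^\infty(VP_s(x,y)-1)\,ds .$$
The matrix $\rho$ is symmetric and positive semidefinite, with unit diagonal and zero row sums. Put
$$\rho_*=\max_{x\ne y}\rho(x,y),\qquad \sigma^2=V^{-1}\sum_y\rho(x,y)^2\ge V^{-1}.$$
The commute time identity gives $\alpha_{\rm loc}=(1+\rho_*)/2$. The quantity $\sigma^2Z^2$ is the sum of the inverse squares of the nonzero eigenvalues of the generator. Hence
$$t_{\rm rel}^2\le\sigma^2Z^2=\int_0^\infty s\,(VP_s(x,x)-1)\,ds.\tag{2}$$

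**Lemma 4.** *(i) We have $(1+c)V\le Z\lesssim V+D^2$ and $V\sigma\lesssim\sqrt V+D^2$.*

*(ii) If $D^2\le V^{1-\varepsilon}$, then $Z\le CV$, $c\le\rho_*\le1-c$, and $\#\{y:\rho(x,y)\ge\lambda^{-2}\}\lesssim1$.*

*Proof.* Let $q=\min\{4,\log V/\log D\}\geq1$. Tessera and Tointon [TT] prove that $V\ge D^q$ implies $|\partial A|\ge c|A|^{1-1/q}$ whenever $|A|\le V/2$. By [MP], this isoperimetric inequality gives
$$P_s(x,y)-1/V\le Cs^{-q/2}\qquad(s>0).$$
Integrate up to time $D^2\lambda^2$ and use (1) afterwards. This gives the upper bounds in (i). Counting the visits to $x$ after zero and two jumps gives $Z/V\ge1+1/\Delta-o(1)$.

In (ii) we have $q\ge2+c$, so $Z\le CV$. The mean of $\mathbb E_yT_x$ over neighbours $y$ of $x$ is $V-1$. Also $\mathbb E_yT_x\ge V/2$ for all $y\neq x$, by the commute time identity. These facts give the bounds on $\rho_*$. Finally,
$$\rho(x,y)\le\int_0^SP_s(x,y)\,ds+CS^{-c},$$
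and the integral sums over $y$ to $S$. Take $S$ to be a large power of $\lambda$. ∎

**Avoidance probabilities.** Let $\mathcal E(K)$ be the minimum of $\sum_{x,y}\mu(x)\mu(y)\rho(x,y)$ over probability measures $\mu$ on $K$. If $\mu$ is the law of $X_{T_K}$, the Markov property gives $\mathbb ET_K=Z\sum_y\mu(y)\rho(y,x)$ for every $x\in K$. This $\mu$ is therefore a minimiser, and $\mathbb ET_K=Z\mathcal E(K)$.

Aldous and Brown [AB] show that, for some $m_K\in[\mathbb ET_K,\mathbb ET_K+t_{\rm rel}]$ and all $t$,
$$(1-t_{\rm rel}/m_K)e^{-t/m_K}\le\mathbb P(T_K>t)\le e^{-t/m_K}.$$
By (1) and (2), $\rho\ge-2\sigma\lambda$. Consequently, if $\sigma\lambda\to0$, $|K|\le C$ and $0\le\alpha\le2$, then $\mathcal E(K)\ge c$ and
$$\mathbb P(K\subseteq U(t_\alpha))=V^{-\alpha/\mathcal E(K)}(1+O(\sigma\lambda)).\tag{3}$$
In particular, $\mathcal E(\{x\})=1$ and $\mathcal E(\{x,y\})=(1+\rho(x,y))/2$.

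**Ranges.** If $m\ge1$ and $m\ge\max_y\mathbb E_y|X[0,s]\cap A|$, then Markov's inequality and the strong Markov property give
$$\mathbb P_y\big(|X[0,s]\cap A|\ge3jm\big)\le2^{-j},\qquad j\in\mathbb N.\tag{4}$$

**Hellinger distance.** For finite measures put $H(\mu,\mu')=\sum_\omega(\sqrt{\mu(\omega)}-\sqrt{\mu'(\omega)})^2$. This functional is jointly convex, decreases under maps, and is at most $\|\mu-\mu'\|_1$. Its square root is a metric, which dominates $d_{\rm TV}$ on probability measures. Up to absolute constants,
$$(\sqrt a-\sqrt b)^2\asymp\min\{|a-b|,(a-b)^2/b\}.\tag{5}$$

## 3. A Poisson approximation theorem

### 3.1. The cost of a sparse modification

Let $\xi$ be a random subset of a finite set $\mathcal P$, with law $\mu$. Let $\nu$ be the product law with inclusion probabilities $w_K\in(0,1/2]$. Let $\mu^S$ be obtained from $\mu$ by resampling the coordinates in $S$ from $\nu$. Define the *energy at $K$* by $e_K=H(\mu,\mu^{\{K\}})$.

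**Lemma 5.** *(i) $H(\mu,\mu^S)\le2\sum_{K\in S}e_K$.*

*(ii) Let $m_1=\mathbb P(K\in\xi,\ \xi\setminus\{K\}\in\cdot)$ and $m_0=\mathbb P(\xi\setminus\{K\}\in\cdot)$. Then $e_K\le9H(m_1,w_Km_0)$.*

*(iii) Let $(S,\Phi)$ be random and independent of $\xi$, where $S\subseteq\mathcal P$ and $\Phi:2^S\to2^S$. Suppose that always $\sum_{K\in S}w_K\le1$ and $\Phi_*\nu_S\le B\nu_S$, where $\nu_S$ is the marginal on $S$. Let $\xi'=(\xi\setminus S)\cup\Phi(\xi\cap S)$ and $g_K=\mathbb P(K\in S)$. Then*
$$H(\xi,\xi')\le C_B\sum_K(w_Kg_K^2+g_Ke_K).$$

*Proof.* (i) Let $f=\sqrt{\mu/\nu}$, and let $\mathbb E_S$ integrate the coordinates in $S$ under $\nu$. By the Efron–Stein inequality,
$$H(\mu,\mu^S)=\mathbb E_\nu\big(f-\sqrt{\mathbb E_Sf^2}\big)^2\le2\,\mathbb E_\nu\mathrm{Var}_Sf\le2\sum_{K\in S}\mathbb E_\nu\mathrm{Var}_Kf\le2\sum_{K\in S}e_K .$$

(ii) We have $e_K=H(m_1,w_Km_0)+H(m_0-m_1,(1-w_K)m_0)$. Now use $(\sqrt{1-s}-\sqrt{1-w})^2\le8(\sqrt s-\sqrt w)^2$, valid for $s\in[0,1]$ and $w\le1/2$.

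(iii) Let $h_\Phi=\Phi_*\nu_S/\nu_S$, viewed as a function on $2^{\mathcal P}$, and let $h=\mathbb Eh_\Phi$. The modification maps $\mu^S$ to $h_\Phi\mu^S$. Also $H(h_\Phi\mu^S,h_\Phi\mu)\le BH(\mu^S,\mu)$. So the triangle inequality, convexity and (i) give
$$H(\mathrm{Law}(\xi'),h\mu)\le C_B\sum_Kg_Ke_K .$$
It remains to bound $H(h\mu,\mu)\le Y:=\int\varphi^2d\mu$, where $\varphi=h-1$.

Let $\nabla_K$ be the difference operator in coordinate $K$. Then $\int\varphi\,d\nu=0$, $|\varphi|\le B$ and $|\nabla_K\varphi|\le Bg_K$. The martingale decomposition under $\nu$ gives
$$\varphi=\sum_K(\omega_K-w_K)\varphi_K,$$
where $\varphi_K$ does not depend on $\omega_K$ and $|\varphi_K|\le Bg_K$. Thus $Y=\sum_K\int\psi_K\,d\mu$, with $\psi_K=(\omega_K-w_K)\varphi_K\varphi$. We have $\|\psi_K\|_\infty\le B^2g_K$ and
$$\Big|\int\psi_K\,d\mu^{\{K\}}\Big|\le B^2w_Kg_K^2,\qquad \int\psi_K^2\,d\mu^{\{K\}}\le C_Bw_Kg_K^2(Y+g_K^2).$$
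Apply $|a-b|\le2\sqrt b\,|\sqrt a-\sqrt b|+(\sqrt a-\sqrt b)^2$ and Cauchy–Schwarz to replace $\mu$ by $\mu^{\{K\}}$. This yields
$$Y\le C_B\sum_K\Big[w_Kg_K^2+g_K\sqrt{w_Ke_K}\,(\sqrt Y+g_K)+g_Ke_K\Big].$$
Since $\sum g_Kw_K\le1$, we have $\sum g_K\sqrt{w_Ke_K}\le(\sum g_Ke_K)^{1/2}$. Solving for $Y$ proves (iii). ∎

### 3.2. The set missed by independent random sets

Let $\mathcal X$ be a set with at most $V$ points. A *pattern family* $\mathcal P$ is a family of nonempty subsets of $\mathcal X$ that contains all singletons, is closed under taking nonempty subsets, and has at most $C_0$ members containing any given point. (For Theorem 1, only singletons are needed.)

Let $x^+$ be the union of the patterns containing $x$, and call $x,y$ *adjacent* if $y\in x^+$. For $W\subseteq\mathcal X$, let $\xi(W)$ be the set of connected components of $W$, for this adjacency, that are patterns.

Fix numbers $q_K>0$ such that
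$$q_{\{x\}}=p,\qquad q_{K'}\le q_K/(2C_0)\quad\text{for patterns }K\subsetneq K'.\tag{6}$$
For $A\subseteq\mathcal X$, let $\mathcal P_A$ be the set of patterns contained in $A$. For $K\in\mathcal P_A$ put
$$w_K^A=\sum_{K\subseteq K'\in\mathcal P_A}(-1)^{|K'\setminus K|}q_{K'}\in[q_K/2,\,3q_K/2].$$
Let $\Pi(A)$ be the union of patterns selected independently with these probabilities.

Fix also a symmetric relation $\approx$ ("near") such that $y\in x^+$ implies $y\approx x$. Let $\mathcal N(F)$ be the set of points near some point of $F$. Let $\mathcal B_x$ consist of the non-patterns $B\ni x$ such that either $B\subseteq x^+$, or $B=\{x,y\}$ with $y\in\mathcal N(x^+)$. The definitions imply:

(★) *A non-pattern containing $x$ that is connected, or is contained in $\mathcal N(x^+)$, contains a member of $\mathcal B_x$.*

Now let $R_1,\dots,R_M$ be independent random subsets of $\mathcal X$. Put $U_J=\mathcal X\setminus\bigcup_{i\notin J}R_i$ and $U=U_\varnothing$. Define
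$$\theta_i(x)=\mathbb P(x\in R_i)+\tfrac1M,\qquad \chi_i(x,y)=\mathbb P(x,y\in R_i)+\theta_i(x)\theta_i(y),$$
$$v(x)=\sum_i\theta_i(x)^2,\quad\gamma=\sum_i\chi_i,\quad\Gamma=M\sum_i\chi_i^2\ge\gamma^2,\quad b(x)=\sum_{B\in\mathcal B_x}\mathbb P(B\subseteq U).$$

**Theorem 6.** *Fix $\delta\in(0,1]$ and $C_0$, and assume the following.*

*(H1) Always $|R_i|\le L$, where $L\ge\max\{1,V/M\}$ and $pL\le V^{-\delta}$.*

*(H2) For all $x$: $\sum_i\theta_i(x)\le C_0\lambda$, $v(x)\le\lambda^{-2}$ and $\mathbb P(x\in U)\le2p$. Also $\gamma(x,y)\le C_0$ unless $x\approx y$.*

*(H3)*
$$\sum_{K\in\mathcal P}\big(\sqrt{\mathbb P(K\subseteq U)}-\sqrt{q_K}\big)^2+\sum_x\Big[b(x)+pv(x)+p^2|\mathcal N(x)|+p^2\sum_y\Gamma(x,y)\Big]\le V^{-\delta}.$$

*Then $d_{\rm TV}(U,\Pi(\mathcal X))\lesssim V^{-\delta/2}$.*

*Proof.* We have $\chi_i(x,y)\le2\theta_i(x)$ and $\sum_y\chi_i(x,y)\le3L\theta_i(x)$. Hence
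$$\gamma(x,y)\lesssim1,\qquad p\sum_y\gamma(x,y)\lesssim V^{-\delta}.\tag{7}$$

Let $m=\lceil2/\delta\rceil$. A *state of level $j\le m$* is a triple $(F,J,A)$ with $|F|\le jC_0$, $|J|\le j\lambda^2$ and $A\cap\mathcal N(F)=\varnothing$. For a state, write
$$\mathbb P'=\mathbb P(\,\cdot\mid F\subseteq U_J),\qquad W=U_J\cap A .$$
Under $\mathbb P'$ the sets $R_i$, $i\notin J$, are independent and conditioned to avoid $F$. Let $e_K$ be the energies of the $\mathbb P'$-law of $\xi(W)$, relative to the weights $w^A$. Define
$$e_j(x\mid F)=\max_{J,A}\sum_{x\in K\in\mathcal P_A}e_K\le 2C_0,$$
where the maximum is over states of level $j$. We bound $e_j$ in terms of $e_{j+1}$.

**Step 1: small sets.** Let $B\subseteq A$ have bounded size. Both $\mathbb P'(B\subseteq W)$ and $\mathbb P(B\subseteq U)$ are products over $i$. The covariance of the events that $R_i$ avoids $B$ and avoids $F$ has absolute value at most $\sum_{x\in B,f\in F}\chi_i(x,f)$. Also $\theta_i\le1/\lambda$ and $\sum_{i\in J}\theta_i(x)\le\sqrt{|J|v(x)}$. Therefore
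$$\Big|\log\frac{\mathbb P'(B\subseteq W)}{\mathbb P(B\subseteq U)}\Big|\le C\sum_{x\in B}\Big(\lambda\sqrt{v(x)}+\sum_{f\in F}\gamma(x,f)\Big)\le C.\tag{8}$$

**Step 2: deleting an independent set.** Let $R$ be independent of $W$, with $|R|\le\lambda^2L$ and $\mathbb P(y\in R)\le g(y)$. We claim that, under $\mathbb P'$,
$$H\big(\xi(W),\xi(W\setminus R)\big)\lesssim V^{-3}+\sum_y\Big[pg(y)^2+g(y)\Big(b(y)+\sum_{y'\in y^+}e_j(y'\mid F)\Big)\Big].\tag{9}$$

Let $S=\{K\in\mathcal P_A:K\subseteq y^+\text{ for some }y\in R\}$. By (H1), $\sum_{K\in S}w_K^A\le V^{-\delta/2}$. Put $k_0=\lceil6/\delta\rceil$. For $\omega\subseteq S$, let $\Phi(\omega)=\{K\setminus R:K\in\omega,\ K\not\subseteq R\}$ if $|\omega|\le k_0$, and let $\Phi(\omega)=\varnothing$ otherwise.

Distinct members of an image come from distinct patterns containing them. So for $|\omega|\le k_0$,
$$\Phi_*\nu_S(\omega)\le\prod_{K\in\omega}\sum_{K'\supseteq K}w^A_{K'}\le C\prod_{K\in\omega}w^A_K\le 2C\nu_S(\omega).$$
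Larger $\omega$ are not images. Thus Lemma 5(iii) applies, with $g_K\le\sum_{y:K\subseteq y^+}g(y)$, and its bound is of the form (9).

The modified configuration equals $\xi(W\setminus R)$ except in two cases.

* $R$ meets a component of $W$ that is not a pattern. By (★) and (8), this has probability at most $C\sum_yg(y)b(y)$.
* $|\xi(W)\cap S|>k_0$. Given $R$, this has probability at most $2V^{-3}+4\sum_{K\in S}e_K$, by Lemma 5(i).

This proves (9).

**Step 3: conditioning on a pattern.** Suppose $j<m$, $K\in\mathcal P_A$ and $A'\subseteq A\setminus\mathcal N(K)$. Let $\mu'$ be the $\mathbb P'$-law of $\xi(W\cap A')$, and let $\mu'_K$ be this law conditioned on $K\subseteq W$. We claim that
$$H(\mu'_K,\mu')\lesssim V^{-3}+\sum_{z\in K}\sum_y\Big[p\Gamma(z,y)+\gamma(z,y)\Big(b(y)+\sum_{y'\in y^+}e_{j+1}(y'\mid F\cup K)\Big)\Big].\tag{10}$$

Put $i\notin J$ in a set $I$ if $R_i$ meets $K$, or if an independent coin of bias $1/M$ shows heads. These events are independent under $\mathbb P'$. Their probabilities satisfy $1/M\le\pi_i\le2\sum_{z\in K}\theta_i(z)$. By (H2) and a Chernoff bound, $|I|\le\lambda^2$ except with probability $V^{-3}$.

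Condition on such an $I$. The set $W'=U_{J\cup I}\cap A'$ has the law attached to the state $(F\cup K,J\cup I,A')$ of level $j+1$. It is independent of $R=\bigcup_{i\in I}R_i$, and $W\cap A'=W'\setminus R$. On the other hand, for every $I$, the measure $\mu_K'$ is the law of $\xi(W'\setminus R')$. Here $R'$ is the union of independent copies of the $R_i$, $i\in I$, conditioned to avoid $F\cup K$.

We compare both laws with that of $\xi(W')$, using (9). For both $R$ and $R'$ we may take
$$g(y)=\sum_{i\in I}g_i(y),\qquad g_i(y)=\frac4{\pi_i}\sum_{z\in K}\chi_i(z,y).$$
Averaging over $I$ gives
$$\mathbb E g(y)=4\sum_{z\in K}\gamma(z,y),\qquad\mathbb E\big[g(y)^2;|I|\le\lambda^2\big]\le\lambda^2\sum_i\pi_ig_i(y)^2\lesssim\sum_{z\in K}\Gamma(z,y),$$
with the first equality replaced by an inequality $\le$ when $J\ne\varnothing$. Convexity of $H$ now proves (10).

**Step 4: the recursion.** Let $x\in K\in\mathcal P_A$, and put $A'=A\setminus\mathcal N(x^+)$ and $Q=W\cap\mathcal N(x^+)$. By (★) and (8), the event that $x\in Q$ and $Q$ is not a pattern has $\mathbb P'$-probability at most $Cb(x)$.

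Outside this event, if $K\subseteq W$, then $Q\subseteq x^+$ is a component of $W$. Consequently, outside this event,
$$\mathbf 1\{K\in\xi(W)\}=\mathbf 1\{Q=K\}=\sum_{K\subseteq K'\in\mathcal P_A}(-1)^{|K'\setminus K|}\mathbf 1\{K'\subseteq W\}.$$
If $Q=K$ or $Q=\varnothing$, then $\xi(W)\setminus\{K\}=\xi(W\cap A')$. So the measures in Lemma 5(ii) satisfy
$$\Big\|m_1-\sum_{K'}(-1)^{|K'\setminus K|}\mathbb P'(K'\subseteq W)\mu'_{K'}\Big\|_1\le Cb(x),\qquad\|m_0-\mu'\|_1\le Cp|\mathcal N(x^+)|.$$
The alternating sum has boundedly many terms, and $q_{K'}\le2w_K^A$ for each of them. Thus Lemma 5(ii) and (5) give
$$e_K\lesssim b(x)+p^2|\mathcal N(x^+)|+\sum_{K'\supseteq K}\Big[\big(\sqrt{\mathbb P'(K'\subseteq W)}-\sqrt{q_{K'}}\big)^2+pH(\mu'_{K'},\mu')\Big].$$

Let $a(x,y)=p\sum_{x'\in x^+,y'\in y^+}\gamma(x',y')$. Inserting (8) and (10), we obtain
$$e_j(x\mid F)\lesssim s(x)+p\sum_{z\in x^+}\sum_{f\in F}\Gamma(z,f)+\sum_ya(x,y)\max_{x\in K\in\mathcal P}e_{j+1}(y\mid F\cup K).\tag{11}$$
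Here $s(x)$ collects all remaining terms. It does not depend on the state, and $\sum_xs(x)\lesssim V^{-\delta}$ by (H3) and (7).

**Step 5: iteration.** By (7), the kernel $a$ is symmetric, has entries $\lesssim p$, and has row sums $\lesssim V^{-\delta}$. Put $\Gamma^+(x,y)=\sum_{x'\in x^+,y'\in y^+}\Gamma(x',y')$. Applying (11) $m$ times gives
$$\sum_xe_0(x\mid\varnothing)\lesssim V^{1-m\delta}+\sum_{j<m}\ \sum_{x_0,\dots,x_j}\ \prod_{i=1}^ja(x_{i-1},x_i)\Big[s(x_j)+p\sum_{l<j}\Gamma^+(x_j,x_l)\Big].$$
The terms containing $s$ contribute $\lesssim V^{-\delta}$. In a term containing $\Gamma^+(x_j,x_l)$, use $a(x_{j-1},x_j)\lesssim p$. Then sum out all variables other than $x_j,x_l$, from the two ends of the chain. What remains is $\lesssim p^2\sum_{x,y}\Gamma(x,y)\le V^{-\delta}$.

Lemma 5(i) with $S=\mathcal P$ now gives $H(\mathrm{Law}(\xi(U)),\nu)\lesssim V^{-\delta}$. By (★), $U$ is the union of the members of $\xi(U)$ except with probability at most $\sum_xb(x)$. ∎

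## 4. Uniformity

**Proposition 7.** *Let $\alpha\in[\varepsilon,1]$ and $t=t_\alpha$. Let $\mathcal P$ be a pattern family on $G$ for which $q_K=\mathbb P(K\subseteq U(t))$ satisfies (6). Declare $x\approx y$ if $\rho(x,y)\ge1/\lambda$ or $y\in x^+$, and define $b$ using $U(t)$. Suppose that*
$$V^{1-\alpha}\sigma\lesssim V^{-\delta},\qquad\sum_xb(x)\lesssim V^{-\delta}.$$
*Then $(X_t,U(t))$ is within $V^{-c}$ in total variation of a uniform vertex together with an independent copy of $\Pi(G)$, where $c=c(\delta)>0$.*

*Proof.* Put $N=pV$, which is asymptotic to $V^{1-\alpha}$ by (3). Let
$$M=\lceil\alpha/(\sigma\lambda)\rceil,\qquad\ell=t/M,\qquad\theta=\ell/Z\sim\sigma\lambda^2 .$$
Then $N\theta\lesssim V^{-\delta}$, $M\theta\le\lambda$, $1/M\le\theta$ and $\ell\ge t_{\rm rel}\lambda^2/2$.

By (1), at total variation cost $V^{-100}$, we may generate the walk as follows. Choose i.i.d. uniform points $\mathbf a=(a_0,\dots,a_M)$, and join consecutive points by independent bridges of duration $\ell$. We apply Theorem 6 conditionally on $\mathbf a$.

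*Bridge estimates.* By the Markov property and (1),
$$\mathbb P_x(T_y\le\ell)\le\frac{\int_0^{2\ell}P_s(x,y)ds}{\int_0^\ell P_s(y,y)ds}\le k(x,y):=\rho(x,y)_++3\theta .$$
Note that $\sum_yk(x,y)\le4V\theta$ and $\sum_yk(x,y)^2\le CV\theta^2$.

Divide a bridge into thirds. By (1), its first two thirds have density at most $2$ with respect to a free walk from its initial point. The same holds for the last two thirds, reversed. The first and last thirds jointly have density at most $2$ with respect to two independent free walks from the endpoints.

Let $R_i$ be the range of the $i$th bridge, replaced by $\varnothing$ if it has more than $L=V\theta\lambda^2$ points. By (4), the probability of any replacement is at most $V^{-100}$. Condition (H1) holds with $\delta/2$. Writing $\kappa_i(x)=k(a_{i-1},x)+k(a_i,x)$, we have, given $\mathbf a$,
$$\theta_i(x)\le3\kappa_i(x),\qquad\chi_i(x,y)\le C\big[(\kappa_i(x)+\kappa_i(y))k(x,y)+\kappa_i(x)\kappa_i(y)\big].\tag{12}$$
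In particular $\sum_{x,y}\chi_i(x,y)^2\le CV^2\theta^4$. Also $|\mathcal N(x)|\le C+\lambda^2V\sigma^2$. So, for every $\mathbf a$,
$$\sum_x\Big[pv(x)+p^2|\mathcal N(x)|+p^2\sum_y\Gamma(x,y)\Big]\lesssim N\theta .$$

*Dependence on the endpoints.* The probability $q_K(\mathbf a)=\mathbb P(K\subseteq U\mid\mathbf a)$ is a product of $M$ factors. Only factors $j$ and $j+1$ involve $a_j$. The squared change in $\sqrt{q_K(\mathbf a)}$ on omitting these two factors is at most
$$C\sum_{x\in K}(\kappa_j(x)+\kappa_{j+1}(x))^2\prod_{i\notin\{j-1,\dots,j+2\}}\mathbb P(R_i\cap K=\varnothing\mid\mathbf a),$$
where indices outside $1,\dots,M$ are ignored. The sum and the product are independent. Their means are at most $C\theta^2$ and, by (3), $Cp$. The Efron–Stein inequality therefore gives
$$\mathbb E\big(\sqrt{q_K(\mathbf a)}-\sqrt{q_K}\big)^2\le CpM\theta^2+V^{-90}\lesssim p\theta.\tag{13}$$

Call $x$ *good* if $q_{\{x\}}(\mathbf a)\le2p$, $\sum_i\kappa_i(x)\le9\lambda$ and $\sum_i\kappa_i(x)^2\le\lambda^{-3}$. By (13), Chebyshev's inequality and Markov's inequality, $x$ is bad with probability $\lesssim\theta$. Using (13) again,
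$$\mathbb E\sum_{x\text{ bad}}\big(p+q_{\{x\}}(\mathbf a)\big)\lesssim N\theta.\tag{14}$$

Let $\mathcal X$ be the set of good points. On $\mathcal X$, (H2) follows from (12). By Markov's inequality, (H3) holds with $\delta/2$, except for a set of $\mathbf a$ of probability $\lesssim V^{-\delta/2}$. Theorem 6 then compares $U\cap\mathcal X$ with $\Pi(\mathcal X)$.

By (14), $U\subseteq\mathcal X$ except with probability $\lesssim V^{-\delta}$. The weights of $\Pi(\mathcal X)$ and $\Pi(G)$ differ only on patterns inside some $x^+$ with $x$ bad, so (14) also bounds the cost of replacing one by the other. Since $X_t=a_M$, the proposition follows. ∎

### Proof of Theorem 1(a)

Take $\mathcal P$ to be the singletons. Since $D^2\le V^{1-\varepsilon}$, Lemma 4(ii) applies, and $\alpha\ge1/2+\varepsilon$. Lemma 4 and (3) give
$$V^{1-\alpha}\sigma\lesssim V^{1/2-\alpha}+V^{-\alpha}D^2\lesssim V^{-\varepsilon},\qquad b(x)\lesssim V^{-\alpha/\alpha_{\rm loc}}\le V^{-1-\varepsilon}.$$
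So Proposition 7 applies with $\Pi(G)=\mathrm{Ber}(p)$. By (3), $H(\mathrm{Ber}(p),\mathrm{Ber}(V^{-\alpha}))\lesssim V^{1-\alpha}\sigma^2$. This proves the first assertion, jointly with an independent endpoint $X_t$.

We turn to $\tau_k$. By the first assertion, whp $\tau_k$ lies within $Z\lambda/\sqrt k$ of $Z\log(V/k)$. Fix a small $\eta>0$. Cover this window by $\lesssim V^\eta$ disjoint cells of length $s=ZV^{-\eta}/\sqrt k$.

For a cell $(t,t+s]$, consider the measure $\mathbb P(\tau_k\in(t,t+s],\,U(\tau_k)\in\cdot)$. At cost $V^{-c}$, replace $U(t)$ by $\mathrm{Ber}(p)$ with $p=e^{-t/Z}$, independent of the subsequent stationary walk. At negligible cost, discard the event that $R=X[t,t+s]$ has more than $2s$ points.

Let $R^{(i)}$ be the first $i$ points of $R$ in order of visit. Let $u_B$ be the uniform law on $k$-subsets of $G\setminus B$. Decomposing according to the point whose visit leaves $k$ points, the measure becomes
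$$\mathfrak m=\mathbb E\Big[\sum_{i\le|R|}c_i\,u_{R^{(i)}};\ |R|\le2s\Big],\qquad c_i=p\,\mathbb P(\mathrm{Bin}(V-i,p)=k)\le\frac{Cp}{\sqrt k}.$$
Thus $\sum_{i\le2s}c_i\le CV^{-\eta}$. For $|B|,|B'|\le2s$,
$$\sum_\omega\frac{u_B(\omega)u_{B'}(\omega)}{u_\varnothing(\omega)}=\prod_{j=0}^{k-1}\frac{(V-j)(V-j-|B\cup B'|)}{(V-j-|B|)(V-j-|B'|)}\le e^{2k|B\cap B'|/V}.$$
Let $R'$ be an independent copy of $R$, and let $|\mathfrak m|$ be the mass of $\mathfrak m$. Cauchy–Schwarz gives
$$\big\|\mathfrak m-|\mathfrak m|u_\varnothing\big\|_1^2\le CV^{-2\eta}\,\mathbb E\big[e^{2k|R\cap R'|/V}-1;\ |R'|\le2s\big].$$
Given $R'$, the mean of $|R\cap R'|$ from any starting point is $\lesssim D^2+s^2/V$, by (1). Multiplied by $k/V$, this is $\lesssim V^{-2\eta}$ for small $\eta$. By (4), the right side above is $\lesssim V^{-4\eta}$.

Summing over cells, the total error is $o(1)$ plus a term $\lesssim V^\eta(V^{-c}+V^{-2\eta})$, which tends to $0$ for small $\eta$. ∎

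## 5. The two obstructions

**Proposition 8.** *Let $p\le V^{-\varepsilon}$ and $N=pV$, and suppose $\min\{N,pD^2\}\ge V^\varepsilon$. Let $\Omega$ be a random set such that, for each fixed $\eta>0$ and all $A\subseteq G$,*
$$\mathbb P\big(\big||\Omega\cap A|-p|A|\big|>V^\eta\sqrt N\big)\le V^{-3}.\tag{15}$$
*Then $\inf_td_{\rm TV}(U(t),\Omega)\to1$.*

*Proof.* We construct a set $A$ such that the time spent outside $A$ fluctuates too much for $|U(t)\cap A|$ to satisfy (15). Put $\eta=\varepsilon/12$ and $\zeta=V^\eta\sqrt N$.

**Step 1: a set with many long excursions.** Let $\beta(r)$ be the volume of a ball of radius $r$. Since $\beta\le V$, the pigeonhole principle gives a dyadic $r\in[DV^{-2\eta},DV^{-\eta}]$ with $\beta(2r)\le C\beta(r)$. Note that $r\ge V^{4\eta}$.

Independently of the walk, mark each vertex independently with probability $1/(\lambda\beta(2r))$. Let $A$ be the set of vertices at distance more than $2r$ from all marks. Call a vertex *deep* if it is within distance $r$ of a mark. Then
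$$\mathbb P(x\notin A)\le1/\lambda,\qquad\mathbb P(x\text{ is deep})\ge c/\lambda .$$
Both events depend only on marks within distance $2r$ of $x$. Whp $|A|\ge V/2$.

Put $\ell=r^2/\lambda^2$ and $m=\max\{1,\lfloor V/(D^2\lambda^5)\rfloor\}$. An excursion from $A$ is *long* if it spends time at least $\ell$ outside $A$. We claim:

(†) *Whp, if $|U(t)|\le V/3$, then at least $mV^{\eta/2}$ long excursions are completed by time $t$.*

Cut the path into successive *crossings*, each ending when the walk is at distance $\lceil D/4\rceil$ from where that crossing began. A ball of this radius has at most $V/2$ vertices. So $|U(t)|\le V/3$ forces the first crossing to end by time $t$. By (1), each crossing has mean duration at most $CD^2\lambda^2$. If $m>1$, then whp the first $m$ crossings end before time $V/2$, while visiting $2V/3$ vertices whp takes longer than $V/2$.

On each of the first $m$ crossings, take the first vertices at distances $5r,10r,\dots$ from its start, and group them into consecutive triples. There are at least $cV^\eta$ triples. Independently, each has type (in $A$, deep, in $A$) with probability at least $c/\lambda$. Whp every one of these crossings has at least $V^{\eta/2}$ such triples.

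Each such triple gives a distinct excursion that travels distance at least $r$. The Carne–Varopoulos bound [LP] says that $j$-step transition probabilities are at most $2e^{-\mathrm{dist}^2/2j}$. It implies that whp the walk never travels distance $r$ within time $\ell$ before time $V^3$. The first $m$ crossings whp end before that time, which proves (†).

**Step 2: anti-concentration.** Fix $A$ with $|A|\ge V/2$, and define
$$\tau=\inf\{u:|U(u)\cap A|<p|A|-\zeta\},\qquad s=\ell\sqrt m/\lambda^3 .$$
We show that, averaging over $A$,
$$\mathbb P\big(t<\tau\le t+s,\ |U(t)|\le V/3\big)\to0.\tag{16}$$

Let $Y_0,Y_1,\dots$ be the successive positions of the jump chain in $A$, and let $\mathsf Q$ be their transition matrix. Then $\tau$ is the arrival time at $Y_{j_*}$, where $j_*$ is determined by $Y$. Let $E_i$ be the time spent outside $A$ between $Y_i$ and $Y_{i+1}$. Given $Y$, the time $\tau$ is a sum of independent variables that include $E_0,\dots,E_{j_*-1}$.

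The mean cover time is at most $V^3$, so whp $j_*\le V^4$. By a union bound, whp $\mathsf Q(Y_i,Y_{i+1})\ge V^{-6}$ for all $i<j_*$. Condition on such a $Y$.

Let $\mathsf P$ be the jump matrix and $P_u^{A^c}$ the heat kernel killed on $A$. On $(0,\infty)$, the variable $E_i$ has density
$$f(u)=\mathsf Q(Y_i,Y_{i+1})^{-1}\sum_{z,z'\notin A}\mathsf P(Y_i,z)P_u^{A^c}(z,z')\mathsf P(z',Y_{i+1}).$$
By the spectral theorem, $f$ extends analytically to $\operatorname{Re}u>0$, with $|f|\le V^6$. So its Taylor polynomial at $T$ of degree $k=\lceil C\lambda\rceil$ is within $V^{-3}$ of $f$ on $[T/2,3T/2]$.

A polynomial $\psi$ of degree $k\geq1$ satisfies $\sup_I|\psi|\le Ck^2|I|^{-1}\int_I|\psi|$ on any interval $I$; this follows from Markov's inequality for derivatives of polynomials. Since $\int f\le1$, we obtain
$$f(T)\le C\lambda^2/\ell\qquad\text{for }T\ge\ell/2 .$$

Put $\ell'=\ell/\lambda^3$. An interval of length $\ell'$ either misses $[\ell,\infty)$ or carries probability at most $1/2$ for $E_i$. Hence
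$$1-\sup_a\mathbb P(E_i\in[a,a+\ell']\mid Y)\ge\tfrac12\mathbb P(E_i\ge\ell\mid Y).$$
For independent $E_i$ and $s\ge\ell'$, the Kolmogorov–Rogozin inequality [R] states that
$$\sup_a\mathbb P\Big(\sum_iE_i\in[a,a+s]\Big)\le\frac{Cs}{\ell'}\Big[\sum_i\big(1-\sup_a\mathbb P(E_i\in[a,a+\ell'])\big)\Big]^{-1/2}.$$
With $\Lambda=\sum_{i<j_*}\mathbb P(E_i\ge\ell\mid Y)$, it gives $\mathbb P(t<\tau\le t+s\mid Y)\le C\sqrt{m/\Lambda}$.

This tends to zero if $\Lambda\ge mV^{\eta/4}$. Otherwise, by Markov's inequality, the conditional probability of $mV^{\eta/2}$ long excursions before $\tau$ is at most $V^{-\eta/4}$. Together with (†), this proves (16).

**Step 3: the test.** Let $R=X[t,t+s]$ and $s'=\min\{s,Z\}$. Let $L_x$ be the time spent at $x$ during $[t,t+s']$. Then $s'^2\le|R|\sum_xL_x^2$ and $\mathbb E\sum_xL_x^2\le4s'Z/V$. So whp $|R|\ge Vs'/(\lambda Z)$. Since $A$ is independent of $R$, whp $|R\cap A|\ge|R|/2$.

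We have $s\gtrsim V^{-4\eta}\max\{D^2,D\sqrt V\}$ and $Z\lesssim V+D^2$. Hence whp
$$p|R\cap A|\gtrsim V^{-4\eta}\sqrt N\min\{\sqrt N,\sqrt{pD^2}\}\ge V^{\eta}\zeta.\tag{17}$$

Let $\mathcal T_A$ be the family of sets $\omega$ such that $|\omega|\le V/3$, $\big||\omega\cap A|-p|A|\big|\le\zeta$, and
$$\max_y\mathbb P_y\big(|\omega\cap A\cap X[0,s]|<p|A\cap X[0,s]|-\zeta\big)\le1/V .$$
By (15), Markov's inequality and a union bound over $y$, we have $\mathbb P(\Omega\in\mathcal T_A)\to1$ uniformly in $A$.

On the event $U(t)\in\mathcal T_A$ we have $\tau>t$. By the Markov property and (17), on this event and up to probability $o(1)$,
$$|U(t+s)\cap A|\le p|A|+2\zeta-p|R\cap A|<p|A|-\zeta ,$$
so that $\tau\le t+s$. By (16), $\mathbb P(U(t)\in\mathcal T_A)\to0$ after averaging over $A$. All estimates are uniform in $t$. ∎

### Proof of Theorem 1(b)

If $\alpha\le2\log D/\log V-\varepsilon/2$, apply Proposition 8. Bernstein's inequality gives (15) for $\mathrm{Ber}(V^{-\alpha})$.

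Otherwise $D^2\le V^{1-\varepsilon/2}$ and $\alpha\le\alpha_{\rm loc}-\varepsilon$. We count pairs, as in [MS]. By transitivity and Lemma 4(ii), a greedy choice gives $\gtrsim V$ disjoint pairs $K$, with $\rho=\rho_*$ within each pair and $\rho\le\lambda^{-2}$ between different pairs. Testing with the uniform measure gives $\mathcal E(K\cup K')\le\mathcal E(K)/2+\lambda^{-2}$. By (3),
$$\mathbb P(K\subseteq U(t_\alpha))\sim V^{-\alpha/\alpha_{\rm loc}},\qquad\mathbb P(K\cup K'\subseteq U(t_\alpha))\le(1+o(1))V^{-2\alpha/\alpha_{\rm loc}}.$$

The number of chosen pairs contained in $U(t_\alpha)$ has mean $\gtrsim V^\varepsilon$. By Chebyshev's inequality, whp it exceeds half its mean. Under $\mathrm{Ber}(V^{-\alpha})$ the mean is smaller by a factor $V^{-c}$, because $\rho_*\ge c$. Markov's inequality finishes the proof. ∎

## 6. The torus

We use standard facts about the walk on $\mathbb Z^d$ [LL]. We have $g(z)\asymp(1+|z|)^{2-d}$. For $z\ne0$ we have $g(z)\le p_dg(0)$, with equality exactly at neighbours of $0$. Also $p_d\le p_3=0.3405\ldots$.

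Periodising the heat kernel up to time $n^2$ and using the spectral gap afterwards gives
$$\rho(x,y)=\frac{g(x-y)}{g(0)}+O(n^{2-d}),\tag{18}$$
where $x-y$ is represented in $[-n/2,n/2]^d$. Thus $\alpha_{\rm loc}\to\alpha_*$. For sets of bounded diameter, the variational formula for capacity and (3) give
$$\mathbb P(K\subseteq U(t_\alpha))\sim V^{-\alpha g(0)\operatorname{cap}K}.\tag{19}$$
Lemma 4 gives $V\sigma\lesssim V^{\alpha_\dagger}$.

### Proof of Theorem 3(a)

We check the hypotheses of Proposition 7. First, $V^{1-\alpha}\sigma\lesssim V^{\alpha_\dagger-\alpha}$.

Next, let $K\in\mathcal P$ and $z\notin K$. The walk on $\mathbb Z^d$ from $z$ hits $K$ with probability at most $p_dg(0)\operatorname{cap}K<2p_d<1$. Since it can escape without hitting $K$, we have $\operatorname{cap}(K\cup\{z\})>\operatorname{cap}K$. There are finitely many shapes, so (19) gives $q_{K'}=o(q_K)$ for $K\subsetneq K'$. This proves (6) and the asymptotics of $w_K$.

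Finally, $|\mathcal B_x|\lesssim1$. Each $B\in\mathcal B_x$ either has diameter at most $r$ and $g(0)\operatorname{cap}B\ge2$, or contains two points at distance more than $r$. By (3) and (18),
$$b(x)\lesssim V^{-2\alpha/(1+Cr^{2-d})}\le V^{-1-\delta}$$
for $r$ large and some $\delta>0$, because $\alpha>1/2$. Proposition 7 applies, uniformly for $\alpha$ in compact subsets of $(\alpha_\dagger,1)$. ∎

### Proof of Theorem 3(b)

Suppose first that $\alpha<2/d$. Split the torus into $n^{o(1)}$ classes, within each of which the coordinates of $\Omega$ are independent. Bernstein's inequality in each class gives (15), and Proposition 8 applies.

Now suppose $\alpha<1/2$, and fix a small $\delta>0$. For $i=1,2$ let $z_i=(\lfloor n^{i\delta}\rfloor,0,\dots,0)$, and let $Y_i$ count the translates of $\{0,z_i\}$ contained in the random set. For $U(t_\alpha)$, (3) and (18) give
$$\mathbb EY_i\ge cV^{1-2\alpha},\qquad\mathbb EY_1/\mathbb EY_2\ge1+cn^{-(d-2)\delta}.$$

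To bound the variance, fix a translate $K$, let $q=\mathbb P(K\subseteq U(t_\alpha))$, and sort the other translates $K'$ by their distance from $K$. We bound $\mathcal E(K\cup K')$ by testing with the uniform measure.

* At distance at most $n^\delta$ there are $O(n^{d\delta})$ translates, and the joint probability is at most $q$.
* At distance between $n^\delta$ and $\sqrt n$ there are $O(n^{d/2})$ translates, and the joint probability is at most $Cq^2$.
* At larger distance the joint probability is at most $(1+O(\lambda n^{-1/2}))q^2$.

Hence $\mathrm{Var}\,Y_i\le n^{-c}(\mathbb EY_i)^2$, with $c>0$ independent of all sufficiently small $\delta$.

For $\Omega$, the two counts have the same mean $V^{1-2\alpha+o(1)}$, and their variances are at most $n^{o(1)}$ times this mean. So for small $\delta$, the event $Y_1>(1+n^{-d\delta})Y_2$ holds whp for $U(t_\alpha)$ and fails whp for $\Omega$. ∎

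### Proof of Theorem 2

We have $\alpha_*>\alpha_\dagger$ for every $d\ge3$; for $d=3$ this is the inequality $p_3>1/3$. Hence $\alpha_c\to\alpha_*$. Theorem 1 gives the first and third limits, and the uniformity of $U(\tau_k)$ above $\alpha_*$.

Let $\alpha=\alpha_*(1+s/\lambda)$. By the uniform version of Theorem 3(a), we may replace $U(t_\alpha)$ by $\Pi$. Its patterns behave as follows.

* Each of the $dV$ nearest-neighbour pairs has weight $(1+o(1))e^{-s}/V$.
* All other patterns with at least two points have strictly larger capacity, so whp none is selected.
* Singletons have weight $V^{-\alpha}(1+O(\sigma\lambda))+O(1/V)$. Their union is therefore within $o(1)$ of $\mathrm{Ber}(V^{-\alpha})$ in Hellinger distance.

Whp $\mathrm{Ber}(V^{-\alpha})$ contains no nearest-neighbour pair. So the total variation distance is, up to $o(1)$, the probability that some such pair is selected. This tends to $1-\exp(-de^{-s})$.

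For discrete time, the set unvisited after $\lfloor t\rfloor$ jumps whp lies between $U(t+\lambda\sqrt t)$ and $U(t-\lambda\sqrt t)$. For $t=t_\alpha$, (3) shows that the expected size of the difference of these sets is $\lesssim V^{1-\alpha}(V^{-1/2}+\sigma)$. This tends to zero for $\alpha$ bounded away from $\alpha_\dagger$ from above, so the first two limits carry over.

Finally, let $\alpha<\alpha_*$, and choose $\alpha'\in(\alpha,\alpha_*)$ close to $\alpha$. Whp both the discrete-time set and $U(\tau_k)$ contain $U(t_{\alpha'})$. By the pair count in the proof of Theorem 1(b), which needs only $D^2\le V^{1-c}$, they contain $\gtrsim V^{1-\alpha'/\alpha_*}$ of the chosen pairs. For $\mathrm{Ber}(V^{-\alpha})$ or a uniform $k$-subset, the expected number is $O(V^{1-2\alpha})$, which is polynomially smaller. So both distances tend to $1$. ∎
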